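\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,mathrsfs}
\usepackage[top=2cm, bottom=2cm, left=2.5cm, right=2.5cm]{geometry}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{coro}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{remark}[definition]{Remark}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cJ}{\mathscr{J}}

\begin{document}
\title[Undecidability of the Splitting Problem]{Undecidability of the Splitting Problem and of the Number of Generators of Polynomial Ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether an algebraic vector bundle on a smooth affine variety over \(\Q\) has a nowhere vanishing section. This holds already for bundles of rank three on one fixed variety of dimension six, and it persists over every real field. As a consequence, the minimal number of generators of a prime ideal of \(\Q[x_1,\ldots,x_{19}]\) is not computable. The proof realizes Diophantine equations by attaching cells to a wedge of quaternionic projective lines inside the category of smooth schemes.
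\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
In what follows, a field is \emph{real} if it can be ordered. A vector bundle on an affine scheme \emph{splits} if it has a trivial direct summand of rank one, that is, a nowhere vanishing section.

This paper is about the splitting problem, which asks for a criterion for a vector bundle to split. Chow-Witt groups were introduced for this purpose by J. Barge and F. Morel \cite{BM}. The model for an answer is the following result of Serre and Morel (see \cite{Se}, \cite[Chapter 8]{Mo}).
\begin{proposition}
Let \(Z\) be a smooth affine variety of dimension \(d\geq2\) over a field of characteristic zero and let \(E\) be a vector bundle of rank \(r\) on \(Z\) with trivial determinant. If \(r>d\), then \(E\) splits. If \(r=d\), then \(E\) splits if and only if its Euler class in \(\widetilde{CH}^d(Z)\) is zero.
\end{proposition}
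Much work has gone into lower ranks. Over algebraically closed fields of characteristic zero, the top Chern class is the only obstruction when \(r=d-1\) (see \cite{AF}, \cite{ABH}), and real varieties are studied in \cite{AFL}. The supply of characteristic classes has grown as well, notably through the quaternionic projective bundle theorem of Panin and Walter \cite{PW} and its version for Milnor-Witt motives due to Yang \cite{Y}. One would like to know whether some system of invariants gives an effective criterion in every rank. We show that none does (see Theorem \ref{main}).
\begin{theorem}\label{intro1}
There is a smooth integral affine \(\Q\)-scheme \(Z\) of dimension \(6\) such that no algorithm decides whether a given vector bundle \(E\) of rank \(3\) on \(Z\) splits. For any real field \(K\), the same holds for the question whether \(E_K\) splits.
\end{theorem}
Here a bundle is given by an idempotent matrix over \(O(Z)\). In fact, every recursively enumerable set of integers occurs as the set of those \(t\) for which \(E_t\) splits, for a computable sequence \((E_t)\) of bundles on a suitable sixfold. The problem is also undecidable in every odd rank \(r\geq3\) (Corollary \ref{odd}).

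Our second result concerns the minimal number \(\mu(I)\) of generators of an ideal \(I\) in a polynomial ring. For homogeneous ideals it is computed by linear algebra. In general one has the following (see \cite{MK}).
\begin{proposition}\label{MK}
Let \(I\) be an ideal in a polynomial ring \(R\) over a field. Then \(\mu(I)\leq\mu(I/I^2)+1\). If \(\mu(I/I^2)\geq\dim(R/I)+2\), then \(\mu(I)=\mu(I/I^2)\).
\end{proposition}
The number itself, however, cannot be computed (see Theorem \ref{ideals}).
\begin{theorem}\label{intro2}
No algorithm decides whether a given ideal of \(\Q[x_1,\ldots,x_{19}]\) can be generated by \(12\) elements. This remains true for prime ideals of height \(10\) which define smooth schemes and can be generated by \(13\) elements.
\end{theorem}
The closest earlier results are topological. \v{C}adek, Kr\v{c}\'al, Matou\v{s}ek, Vok\v{r}\'{\i}nek and Wagner \cite{CKMVW} proved that the extension problem for maps to \(S^2\) is undecidable, by encoding quadratic equations in Whitehead products. Manin and Weinberger \cite{MW} obtained undecidability results for immersions from the fact that the top Pontryagin class is the square of the Euler class. We use both ideas.

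These results do not transfer formally to finitely generated rings. A continuous section over the real points becomes algebraic only after inverting a function which depends on the section, whereas our variety must be fixed before any solution is known. So we need one variety on which \emph{every} integral solution of a system of equations yields a polynomial section. We build it from a smooth non-separated fourfold, whose charts attach cells along sums of motivic Whitehead products. The required sections are then produced by \(\A^1\)-homotopy theory. The argument needs an ordering of the field and an odd rank. We make no claim about algebraically closed fields, about even ranks, or about varieties of dimension \(4\) and \(5\).

Section \ref{prelim} collects the facts from \(\A^1\)-homotopy theory that we use. Section \ref{dio} brings Diophantine equations into a special shape. The Whitehead products are computed in Section \ref{white}, and the fourfold is constructed in Section \ref{four}. Theorem \ref{intro1} is proved in Section \ref{split} and Theorem \ref{intro2} in Section \ref{gen}.

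\textbf{Conventions.}
\begin{enumerate}
\item Schemes are of finite type over \(\Q\) unless a field is indicated. They need not be separated.
\item We write \(\mathscr{H}(\Q)\) for the homotopy category of motivic spaces \cite{MV} and \([-,-]\) for its morphisms.
\item Two vector bundles, possibly of different ranks, are \emph{stably equivalent} if they become isomorphic after adding trivial bundles.
\end{enumerate}

\section{Motivic spaces}\label{prelim}
\subsection{Vector bundles}
Every smooth scheme represents a motivic space, and a covering by two open subschemes gives a homotopy pushout square. Real realization is a functor from motivic spaces to spaces which preserves homotopy colimits and sends a smooth scheme \(X\) to the weak homotopy type of \(X(\R)\).

Set \(\bS=\A^3\setminus0\), regarded as a space of rows. Let \(p:SL_3\longrightarrow\bS\) be the first row and let \(\mathscr{K}\subseteq O_{\bS}^{\oplus3}\) be the kernel of the tautological row. The bundle \(\mathscr{K}\) is oriented: a basis \((k_1,k_2)\) of its fibre at \(s\) has determinant one if \(\det(k_1,k_2,y)=1\) for a vector \(y\) with \(s(y)=1\).
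\begin{proposition}\label{rep}
Let \(Z\) be a smooth affine scheme.
\begin{enumerate}
\item The set \([Z,BGL_r]\) is the set of isomorphism classes of vector bundles of rank \(r\) on \(Z\).
\item Every element of \([Z,SL_3]\) is represented by a morphism of schemes.
\item The sequence \(SL_3\xrightarrow{p}\bS\xrightarrow{\mathscr{K}}BSL_2\) is a fibre sequence of motivic spaces.
\end{enumerate}
\end{proposition}
\begin{proof}
See \cite[Chapter 8]{Mo}, \cite{AHW1} and \cite{AHW2}.
\end{proof}

\subsection{Homotopy sheaves of a wedge}
We recall some results of \cite[Chapters 6 and 7]{Mo}. The spaces \(\bS\), \(BSL_2\) and \((\mathbb{P}^1)^{\wedge2}\) are \(\A^1\)-simply connected, and \(SL_3\) is an \(\A^1\)-connected group. For such targets, pointed and free homotopy classes agree. We have \(\A^4\setminus0\simeq S^3\wedge\mathbb{G}_m^{\wedge4}\), so for an \(\A^1\)-simply connected space \(Y\) we have an abelian group
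\[[\A^4\setminus0,Y]=\pi_3^{\A^1}(Y)_{-4}(\Q).\]
Homotopy classes of self-maps of \(\A^4\setminus0\) are classified by their degree in \(GW(\Q)\), and a linear automorphism \(L\) has degree \(\langle\det L\rangle\). In particular, \(L\) is homotopic to the identity if \(\det L\) is a square.

In the next statement, \(\otimes^{\A^1}\) is the tensor product of strictly \(\A^1\)-invariant sheaves.
\begin{proposition}\label{wedge}
For pointed \(\A^1\)-simply connected spaces \(Y_1,\ldots,Y_m\), there is a natural isomorphism
\[\pi_3^{\A^1}\Big(\bigvee_jY_j\Big)\cong\bigoplus_j\pi_3^{\A^1}(Y_j)\oplus\bigoplus_{i<j}\pi_2^{\A^1}(Y_i)\otimes^{\A^1}\pi_2^{\A^1}(Y_j).\]
\end{proposition}
\begin{proof}
The case \(m=2\) is in \cite[\S4]{AWW}. The fibre of \(Y_1\vee Y_2\longrightarrow Y_1\times Y_2\) is \(S^1\wedge\Omega Y_1\wedge\Omega Y_2\). By Morel's connectivity and Hurewicz theorems, this fibre is \(\A^1\)-\(2\)-connected and its third homotopy sheaf is the stated tensor product. The long exact sequence is split by the inclusions of the two summands. It also shows that \(\pi_2^{\A^1}\) is additive on wedges, so the general case follows by induction.
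\end{proof}

\section{Elementary quadratic systems}\label{dio}
For a tuple of integers \(z=(z_i)\), put \(Q(z)=\sum_{i<j}z_iz_j\). For \(n\in\Z^m\) and \(J\subseteq\{1,\ldots,m\}\), put \(Q_J(n)=Q((n_j)_{j\in J})\).
\begin{definition}
An elementary system consists of an integer \(m\geq 2\), a set \(\cJ\) of subsets of \(\{1,\ldots,m\}\) having at least two elements, and integers \(b=(b_J)_{J\in\cJ}\) such that \(b_J=0\) whenever \(|J|>2\). A solution is a vector \(n\in\Z^m\) with \(Q_J(n)=b_J\) for all \(J\in\cJ\).
\end{definition}
\begin{proposition}\label{system}
Let \(\mathscr{R}\subseteq\Z\) be recursively enumerable. There are \(m\), \(\cJ\), a pair \(J_*\in\cJ\) and integers \(b_J\) for \(J\neq J_*\) such that, on setting \(b_{J_*}=t\), one gets an elementary system which has a solution if and only if \(t\in\mathscr{R}\).
\end{proposition}
\begin{proof}
Start with two variables \(u,u'\) and the equation \(uu'=1\). All equations are invariant under \(n\longmapsto-n\), so we may assume \(u=1\). An equation \(uv=b\) then gives a new variable \(v\) any prescribed value, in particular the value \(t\).

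Call a relation among integers \emph{definable} if it is a projection of the solution set of finitely many equations \(Q(z)=0\), where the entries of each \(z\) are constants and distinct variables. By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Ma}, \(\mathscr{R}\) is a projection of the set of integral zeros of an integral polynomial. Since \(2xy=(x+y)^2-x^2-y^2\), it suffices to show that equality, addition and squaring are definable.

\emph{Step 1.} Let \(x,y\) be tuples. We claim that the equations
\[Q(x,a,b)=Q(y,a,b)=Q(x,a,b,1,c,d)=Q(y,a,b,1,c,d)=0\]
have a solution \(a,b,c,d\in\Z\) if and only if \(\sum x_i=\sum y_i\) and \(Q(x)=Q(y)\).

For a tuple \(z\) with sum \(s\), we have
\[Q(z,a,b)=(a+s)(b+s)+Q(z)-s^2.\]
This vanishes for \(a=1-s\) and \(b=s^2-Q(z)-s\), which depend only on \(s\) and \(Q(z)\). Applying this twice proves that the condition is sufficient.

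Conversely, given a solution, let \(s,s'\) be the sums of \((x,a,b)\) and \((y,a,b)\). Then
\[s(1+c+d)+Q(1,c,d)=0=s'(1+c+d)+Q(1,c,d).\]
If \(1+c+d=0\), then \(Q(1,c,d)=0\), and hence \(1+c^2+d^2=0\), which is impossible. So \(s=s'\). Thus \(x\) and \(y\) have the same sum, and the first two equations give \(Q(x)=Q(y)\).

The condition in the claim says that \(x\) and \(y\) have the same sum and the same sum of squares. Tuples of length one show that equality is definable, so variables may now be repeated. Consequently, every \(\Z\)-linear relation among vectors \(\varphi(x)=(x,x^2)\), with \(x\) a variable or a constant, is definable.

\emph{Step 2.} Given a variable \(x\), introduce \(x_+,x_-\) subject to
\[\varphi(x_+)+\varphi(x_-)=2\varphi(x)+\varphi(1)+\varphi(-1).\]
This means that \(x_{\pm}=x\pm\epsilon_x\) with \(\epsilon_x\in\{1,-1\}\). Put \(\delta_x=\varphi(x_+)-\varphi(x_-)=\epsilon_x(2,4x)\) and \(\delta=\varphi(1)-\varphi(-1)=(2,0)\). Do the same for a new variable \(w\) and impose \(2\delta_x=\delta_w+\delta\). This holds exactly when \(\epsilon_x=\epsilon_w=1\) and \(w=2x\).

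So the vector \(\delta_x-\delta=(0,4x)\) may be used in our linear relations. This defines addition. Finally, \(y=x^2\) is equivalent to the existence of \(x'\) with \(x+x'=0\) and \((0,4y)=2\varphi(x)+2\varphi(x')\).
\end{proof}

\section{Quaternionic lines and Whitehead products}\label{white}
\subsection{The attaching maps}
Let \(\Sigma\) be the scheme obtained by gluing two copies \(\Sigma^0,\Sigma^1\) of \(\A^2\) along \(\A^2\setminus0\). We point it by the origin of \(\Sigma^0\) and write \(o\) for the origin of \(\Sigma^1\). It is a model of the quaternionic projective line (see \cite{ADF}):
\[\Sigma\simeq S^1\wedge(\A^2\setminus0)\simeq(\mathbb{P}^1)^{\wedge2}\simeq HP^1.\]
Let \(\Sigma^{\vee m}\) be the open subscheme of the product \(\Sigma^{\times m}\) where at most one coordinate is \(o\). It is the union of the \(m\) open sets \(\Sigma^0\times\cdots\times\Sigma\times\cdots\times\Sigma^0\), any two of which meet in the same affine space. Hence the inclusion of the wedge of the \(m\) axes into \(\Sigma^{\vee m}\) is an equivalence. This is compatible with the coordinate projections.

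For \(j=1,\ldots,m\), define
\[\ell_j:\A^4=\A^2\times\A^2\longrightarrow\A^2,\qquad\ell_j(v,w)=v+jw.\]
If \(i\neq j\), then \(L_{ij}=(\ell_i,\ell_j)\) is an automorphism of \(\A^4\) with determinant \((j-i)^2\). So it acts on \(\A^4\setminus0\) as the identity up to homotopy, and at most one \(\ell_j\) vanishes at any point of \(\A^4\setminus0\).
\begin{definition}\label{maps}
\begin{enumerate}
\item For \(J\subseteq\{1,\ldots,m\}\), let \(\overline{\alpha}_J:\A^4\longrightarrow\Sigma^{\times m}\) be the morphism whose \(j\)-th coordinate is \(\ell_j\), with values in \(\Sigma^1\) if \(j\in J\) and in \(\Sigma^0\) otherwise. It restricts to \(\alpha_J:\A^4\setminus0\longrightarrow\Sigma^{\vee m}\).
\item Let \(\omega:\A^4\setminus0\longrightarrow\Sigma^{\vee2}\) be the inclusion of \((\Sigma^1\times\Sigma^1)\setminus(o,o)\).
\item Let \(\sigma\in[\Sigma,\bS]\) be given by \(x\longmapsto(x,1)\) on \(\Sigma^0\) and by \(x\longmapsto(x,-1)\) on \(\Sigma^1\), glued over \(\A^2\setminus0\) by the homotopy \((x,\tau)\), \(\tau\in\A^1\).
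\item For \(a\in\Z\), let \(d_a\in[\Sigma,\Sigma]\) be \(a\) times the identity. For \(n\in\Z^m\), let \(s_n\in[\Sigma^{\vee m},\bS]\) be the map which is \(\sigma\circ d_{n_j}\) on the \(j\)-th summand.
\item Put \(\theta=s_{(1,1)}\circ\omega\in[\A^4\setminus0,\bS]\).
\end{enumerate}
\end{definition}
The real realization of \(\sigma\) identifies \(S^2\) with the boundary of a solid cylinder around the origin of \(\R^3\). So it has degree \(\pm1\).
\begin{proposition}\label{quadratic}
We have \(s_n\circ\alpha_J=Q_J(n)\,\theta\) in \([\A^4\setminus0,\bS]\).
\end{proposition}
\begin{proof}
By Proposition \ref{wedge}, an element of \([\A^4\setminus0,\Sigma^{\vee m}]\) is determined by its projections to the wedges of two summands. Let \(i<j\). If \(i,j\in J\), the corresponding projection of \(\alpha_J\) is \(\omega\circ L_{ij}=\omega\). Otherwise it extends to a morphism \(\A^4\longrightarrow\Sigma^{\vee2}\), so it is zero. Both projections of \(\omega\) to \(\Sigma\) factor through \(\Sigma^1\), so they are zero as well. Therefore
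\[\alpha_J=\sum_{i<j,\ i,j\in J}\iota_{ij}\circ\omega,\]
where \(\iota_{ij}\) is the inclusion of the summands \(i\) and \(j\). Moreover, \(\omega\) lies in the summand coming from \(\pi_2^{\A^1}(\Sigma)\otimes^{\A^1}\pi_2^{\A^1}(\Sigma)\). By the Hurewicz theorem, \(d_a\) acts on \(\pi_2^{\A^1}(\Sigma)\) as multiplication by \(a\). Hence \((d_a\vee d_b)\circ\omega=ab\,\omega\), and \(s_n\circ\iota_{ij}\circ\omega=n_in_j\theta\).
\end{proof}

\subsection{Lifting to \(SL_3\)}
To obtain nonzero right-hand sides, we lift \(\theta\) to \(SL_3\) after deleting a closed subset without real points. Put \(N(x)=x_1^2+x_2^2\) and
\[B=\{N\neq0\}\subseteq\A^2\setminus0,\qquad\Omega=(B\times\A^2)\cup(\A^2\times B)\subseteq\A^4\setminus0.\]
\begin{proposition}\label{lift}
There is \(\gamma\in[\Omega,SL_3]\) such that \(p\circ\gamma^b=(b\,\theta)|_{\Omega}\) for every \(b\in\Z\).
\end{proposition}
\begin{proof}
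Let \(\Sigma_B\) be obtained by gluing \(\Sigma^0\) and \(\Sigma^1\) along \(B\) only. We first compute the composite
\[\Sigma_B\longrightarrow\Sigma\xrightarrow{\sigma}\bS\xrightarrow{\mathscr{K}}BSL_2.\]
The kernel of \((x,1)\) has an oriented trivialization given by projection to the first two coordinates. The kernel of \((x,-1)\) has one given by the same projection followed by \(\mathrm{diag}(1,-1)\). Over \(B\times\A^1\), the kernel of \((x,\tau)\) has the oriented basis
\[(x^{\perp},0),\qquad(-\tau x/N(x),1),\qquad\text{where }x^{\perp}=(-x_2,x_1).\]
Comparing \(\tau=1\) with \(\tau=-1\), we see that the transition function is the reflection \(x\longmapsto-x\), \(x^{\perp}\longmapsto x^{\perp}\), followed by \(\mathrm{diag}(1,-1)\). It takes values in the commutative group \(SO(N)\subseteq SL_2\). So the composite classifies the bundle associated with a Zariski locally trivial \(SO(N)\)-torsor on \(\Sigma_B\).

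The product of the two pull-backs of this torsor gives a map \(\Sigma_B\times\Sigma_B\longrightarrow BSL_2\). Consider its restriction to
\[(\Sigma_B\times\Sigma^0)\cup(\Sigma^0\times\Sigma_B)\simeq\Sigma_B\vee\Sigma_B.\]
It agrees with the pull-back of \(\mathscr{K}\circ s_{(1,1)}\) on each summand, hence on the wedge, since \(BSL_2\) is \(\A^1\)-simply connected. The displayed open set meets the contractible chart \(\Sigma^1\times\Sigma^1\) exactly in \(\Omega\). Therefore \(\mathscr{K}\circ\theta|_{\Omega}\) is null. By Proposition \ref{rep}(3), \(\theta|_{\Omega}=p\circ\gamma\) for some \(\gamma\).

Finally, point \(B\) by \((1,0)\). The inclusion \(\Omega\subseteq\A^4\setminus0\) is the join of two copies of \(B\subseteq\A^2\setminus0\). So it is equivalent to the suspension
\[S^1\wedge B\wedge B\longrightarrow S^1\wedge(\A^2\setminus0)\wedge(\A^2\setminus0).\]
Thus both maps \([\A^4\setminus0,\bS]\longrightarrow[\Omega,\bS]\longleftarrow[\Omega,SL_3]\) are homomorphisms for the group laws given by \(S^1\). On \([\Omega,SL_3]\) this law is pointwise multiplication, by the Eckmann-Hilton argument. The formula for all \(b\) follows.
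\end{proof}

\section{The fourfold of an elementary system}\label{four}
\subsection{Construction}
Fix \(m\) and \(\cJ\), and put \(N_j=N\circ\ell_j\). Take copies \(U_0,\ldots,U_m\) of \(\A^4\). Let \(Y\) be the scheme obtained by gluing each \(U_j\), \(j\geq1\), to \(U_0\) along \(\{N_j\neq0\}\) by the identity. The morphisms \(\overline{\alpha}_{\emptyset}\) on \(U_0\) and \(\overline{\alpha}_{\{j\}}\) on \(U_j\) glue to
\[\pi:Y\longrightarrow\Sigma^{\vee m}.\]
For \(J\in\cJ\), put
\[\Omega_J=\bigcup_{j\in J}\{N_i\neq0\text{ for all }i\in J\setminus\{j\}\}\subseteq\A^4\setminus0.\]
Sending the \(j\)-th open set into \(U_j\) by the identity defines an open immersion \(a_J:\Omega_J\longrightarrow Y\). Checking on each of these open sets, we find
\begin{equation}\label{restriction}
\pi\circ a_J=\alpha_J|_{\Omega_J}.
\end{equation}
We have \(\Omega_J(\R)=\R^4\setminus0\). Choose an affine open \(W_J\subseteq\Omega_J\) with the same real points, by inverting the sum of the squares of a set of generators of the ideal of \(\A^4\setminus\Omega_J\).

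If \(J=\{i,j\}\) with \(i<j\), then \(\Omega_J=L_{ij}^{-1}(\Omega)\). By Proposition \ref{rep}(2), we may choose a morphism \(\gamma_J:W_J\longrightarrow SL_3\) representing \(\gamma\circ L_{ij}\). If \(|J|>2\), put \(\gamma_J=1\). Since \(L_{ij}\) is homotopic to the identity of \(\A^4\setminus0\), Proposition \ref{lift} gives
\begin{equation}\label{clutch}
p\circ\gamma_J^{b_J}=(b_J\,\theta)|_{W_J}
\end{equation}
for every elementary system \((m,\cJ,b)\) and every \(J\in\cJ\).
\begin{definition}
Let \(X\) be the smooth fourfold obtained by gluing to \(Y\), for each \(J\in\cJ\), a new copy \(U_J\) of \(\A^4\) along \(a_J:W_J\longrightarrow Y\). Let \(V_b\) be the vector bundle of rank three on \(X\) which is trivial on \(Y\) and on each \(U_J\), a row \(v\) over \(U_J\) being identified over \(W_J\) with the row \(v\gamma_J^{b_J}\) over \(Y\).
\end{definition}
The scheme \(X\) and the morphisms \(\gamma_J\) do not depend on \(b\).
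\begin{proposition}\label{sufficient}
Suppose that \(n\) is a solution of \((m,\cJ,b)\). Then \(V_b\setminus0\longrightarrow X\) has a section in \(\mathscr{H}(\Q)\) which is given by \(s_n\circ\pi\) over \(Y\). For every morphism \(g:Z\longrightarrow X\) with \(Z\) smooth and affine, the bundle \(g^*V_b\) splits.
\end{proposition}
\begin{proof}
Over \(Y\) we take the section of \(Y\times\bS\) given by \(s_n\circ\pi\). Over \(U_J\) we take the constant section \((1,0,0)\). In the trivialization over \(Y\), their restrictions to \(W_J\) are \((Q_J(n)\theta)|_{W_J}\), by (\ref{restriction}) and Proposition \ref{quadratic}, and \(p\circ\gamma_J^{b_J}\). These are homotopic maps to \(\bS\) by (\ref{clutch}). Since \(X\) is the homotopy pushout of \(Y\longleftarrow\coprod W_J\longrightarrow\coprod U_J\), the sections glue.

The pull-back of \(V_b\) to \(V_b\setminus0\) has a nowhere vanishing section. So its classifying map lifts to \(B(GL_2\ltimes\mathbb{G}_a^2)\simeq BGL_2\). Using the section just constructed, the classifying map of \(V_b\) lifts to \(BGL_2\) too. Now restrict to \(Z\) and apply Proposition \ref{rep}(1).
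\end{proof}

\subsection{Real points}
The charts \(U_j\) and \(U_J\) have affine pairwise intersections, so \(X\) has affine diagonal. As \(X\) is regular, the complement of each chart is the support of a Cartier divisor. Hence \(X\) has an ample family of line bundles. By the Jouanolou-Thomason lemma \cite[Proposition 4.4]{W}, there is a torsor \(\widetilde{X}\longrightarrow X\) under a vector bundle with \(\widetilde{X}\) affine.

The map \(\widetilde{X}(\R)\longrightarrow X(\R)\) is a fibre bundle with contractible fibres. We use it to identify the singular cohomology of the two spaces, and we take the characteristic classes of \(V_b\) on the manifold \(\widetilde{X}(\R)\).
\begin{proposition}\label{real}
The space \(X(\R)\) is simply connected. The groups \(H^2(X(\R),\Z)\) and \(H^4(X(\R),\Z)\) have bases \((x_j)_{1\leq j\leq m}\) and \((z_J)_{J\in\cJ}\) such that, with \(x(n)=\sum n_jx_j\),
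\[x(n)^2=2\sum_JQ_J(n)z_J,\qquad w_2(V_b)=0,\qquad p_1(V_b)=8\sum_Jb_Jz_J.\]
\end{proposition}
\begin{proof}
On real points, \(N_j\neq0\) means \(\ell_j\neq0\). So \((U_0\cup U_j)(\R)\cong\Sigma(\R)\times\R^2\), and \(\pi\) induces a weak equivalence from \(Y(\R)\) to a wedge of \(m\) two-spheres. Each \(U_J(\R)=\R^4\) is glued along \(\R^4\setminus0\), which attaches a four-cell. This gives simple connectivity and the bases. Here \(z_J\) is the class supported at the origin of \(U_J\), with its standard orientation.

The morphisms \(\overline{\alpha}_J\) extend \(\pi\) to \((\pi_1,\ldots,\pi_m):X\longrightarrow\Sigma^{\times m}\). We take for \(x_j\) the pull-back under \(\pi_j\) of the class of the point \(o\). Then \(x_j^2=0\), since \(\Sigma(\R)\simeq S^2\). For \(i\neq j\), the preimage of \((o,o)\) under \((\pi_i,\pi_j)\) consists of the origins of the \(U_J\) with \(i,j\in J\). Near these points the map is \(L_{ij}\), which preserves orientation. Hence \(x_ix_j=\sum_{J\ni i,j}z_J\), which proves the first formula.

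The class \(w_2(V_b)\) vanishes since it is detected on \(Y(\R)\). The coefficient of \(z_J\) in \(p_1(V_b)\) can be computed on \((Y\cup U_J)(\R)\). The single equation \(Q_J(n)=b_J\) has a solution \(n\): take the two relevant entries to be \(1\) and \(b_J\) if \(|J|=2\), and \(n=0\) otherwise. Apply Proposition \ref{sufficient} to this equation and take real realizations. Over \((Y\cup U_J)(\R)\), we get a nowhere vanishing section of \(V_b\) whose complement \(F\) is, over \(Y(\R)\), the pull-back of the tangent bundle of \(S^2\) under \(s_n\circ\pi\). Thus \(e(F)=\pm2x(n)\). On this open set we obtain
\[p_1(V_b)=e(F)^2=8Q_J(n)z_J=8b_Jz_J.\qedhere\]
\end{proof}

\section{Undecidability of the splitting problem}\label{split}
The affine variety \(\widetilde{X}\) already suffices for undecidability. The next two lemmas reduce the dimension to six.
\begin{lemma}\label{manifold}
There are a compact, simply connected, stably parallelizable \(6\)-manifold \(M\) with boundary and a map \(f:M\longrightarrow\widetilde{X}(\R)\) such that \(f^*\) is bijective on \(H^2(-,\Z)\) and injective on \(H^4(-,\Q)\).
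\end{lemma}
\begin{proof}
Framed bordism agrees rationally with homology. So \(H_4(\widetilde{X}(\R),\Q)\) is spanned by the images of finitely many closed stably parallelizable \(4\)-manifolds \(M_{\lambda}\). The target is simply connected, so framed surgery makes each \(M_{\lambda}\) simply connected (see \cite[\S5]{KM}). Add to this list \(m\) copies of \(S^2\times S^2\), mapped through the first projection onto spheres representing a basis of \(H_2(\widetilde{X}(\R),\Z)\).

Let \(M_0\) be the boundary connected sum of the \(M_{\lambda}\times D^2\). It is homotopy equivalent to \(\bigvee M_{\lambda}\) and it maps to \(\widetilde{X}(\R)\), surjectively on \(H_2\). Every class in \(H_2(M_0)\) is represented by a sphere in the connected \(5\)-manifold \(\partial M_0\). By general position, a basis of the kernel on \(H_2\) is represented by disjoint embedded spheres in \(\partial M_0\). Their normal bundles are stably trivial of rank three, hence trivial.

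Attach \(3\)-handles along these spheres to get \(M\). The map extends over the handles by the Hurewicz theorem. The stable framing extends since \(\pi_2(SO)=0\). The resulting map \(f\) is bijective on \(H_2(-,\Z)\) and surjective on \(H_4(-,\Q)\), as required.
\end{proof}
The following is the approximation argument of Nash and Artin-Mazur (see \cite{AM}), carried out over \(\Q\).
\begin{lemma}\label{algebraic}
There are a smooth integral affine \(\Q\)-scheme \(Z\) of dimension \(6\) with stably trivial cotangent bundle, a morphism \(g:Z\longrightarrow\widetilde{X}\) and a continuous map \(i:M\longrightarrow Z(\R)\) such that \(g\circ i\) is homotopic to \(f\).
\end{lemma}
\begin{proof}
Embed \(\widetilde{X}\) in some \(\A^e\) as a closed subscheme. For large \(c\), the manifold \(M\times D^c\) embeds in \(\R^{6+c}\), since \(M\) is stably parallelizable. Choose polynomial maps over \(\Q\)
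\[\eta:\A^{6+c}\longrightarrow\A^c,\qquad\phi:\A^{6+c}\longrightarrow\A^e\]
such that, on \(M\times D^c\), the map \(\eta\) is \(C^1\)-close to the second projection and \(\phi\) is close to \(f\) composed with the first projection.

Let \(Z_1\) be the open subscheme of \(\{\eta=0\}\) where the sum of the squares of the maximal minors of the Jacobian of \(\eta\) is invertible. It is smooth and affine of dimension \(6\), with stably trivial cotangent bundle. For each \(y\in M\), the map \(\eta\) has a unique zero in \(\{y\}\times D^c\). This defines a continuous map \(i_1:M\longrightarrow Z_1(\R)\) with \(\phi\circ i_1\) close to \(f\).

Let \(\nu\subseteq\widetilde{X}\times\A^e\) be the conormal bundle and let \(a:\nu\longrightarrow\A^e\) be \((x,y)\longmapsto x+y\). The morphism \(a\) is \'etale at the real points of the zero section. By inverting a sum of squares, choose an affine open \(\nu^{\circ}\) of the \'etale locus which contains all real points of that locus. Over a tubular neighbourhood of \(\widetilde{X}(\R)\), the map \(a\) has a continuous section with values in \(\nu^{\circ}(\R)\), whose projection to \(\widetilde{X}(\R)\) is the tubular retraction.

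Hence \(i_1\) lifts to a map \(i\) from \(M\) to the real points of \(Z_1\times_{\A^e}\nu^{\circ}\). This scheme is affine and \'etale over \(Z_1\). Let \(Z\) be its connected component containing \(i(M)\) and let \(g\) be the projection to \(\widetilde{X}\). Then \(g\circ i\) is close to \(f\), and so homotopic to it.
\end{proof}
\begin{theorem}\label{main}
Let \(\mathscr{R}\subseteq\Z\) be recursively enumerable. There are a smooth integral affine \(\Q\)-scheme \(Z\) of dimension \(6\), with stably trivial cotangent bundle, and a computable sequence \((E_t)_{t\in\Z}\) of vector bundles of rank \(3\) on \(Z\) such that, for any real field \(K\), the following are equivalent:
\begin{enumerate}
\item \(t\in\mathscr{R}\);
\item \(E_t\) splits;
\item \((E_t)_K\) splits;
\item \((E_t)_K\) is stably equivalent to a vector bundle of rank \(2\).
\end{enumerate}
\end{theorem}
\begin{proof}
Take the system \((m,\cJ,b)\) of Proposition \ref{system}, where \(b_{J_*}=t\). Construct \(X\), \(M\) and \(Z\) as above; none of them depends on \(t\). Let \(E_t\) be the pull-back of \(V_b\) to \(Z\).

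We first check computability. Fix a presentation of \(O(Z)\) and a finite covering of \(Z\) by principal open sets, each of which maps into \(Y\) or into some \(U_J\). These and the pull-backs of the \(\gamma_J\) are a finite amount of data, independent of \(t\). The transition matrices of \(E_t\) are products of at most two matrices \(\gamma_J^{\pm b_J}\), so they are computable from \(t\). An idempotent matrix for \(E_t\) is then found by enumerating idempotents together with trivializations of their images over the covering, until these transition matrices occur.

The implication (1)\(\Longrightarrow\)(2) is Proposition \ref{sufficient}, and (2)\(\Longrightarrow\)(3)\(\Longrightarrow\)(4) are clear.

Suppose that (4) holds. It is witnessed by finitely many matrices over \(O(Z_K)\): an idempotent of trace \(2\) and a pair of mutually inverse stable isomorphisms. Their coefficients solve a finite system of polynomial equations over \(\Q\) in a real field. By the Tarski-Seidenberg principle this system has a solution in \(\R\). So we may assume \(K=\R\).

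Pulling back along \(i\), we get a real plane bundle \(F\) on \(M\) which is stably equivalent to \(f^*V_b\). It is orientable since \(M\) is simply connected. Its Euler class reduces modulo \(2\) to \(f^*w_2(V_b)=0\). By Lemma \ref{manifold}, \(e(F)=2f^*x(n)\) for some \(n\in\Z^m\). Proposition \ref{real} now gives
\[8\sum_JQ_J(n)f^*z_J=e(F)^2=p_1(F)=8\sum_Jb_Jf^*z_J.\]
The classes \(f^*z_J\) are linearly independent over \(\Q\). So \(n\) is a solution of the system, and \(t\in\mathscr{R}\).
\end{proof}
Taking for \(\mathscr{R}\) a set which is not recursive proves Theorem \ref{intro1}.
\begin{coro}\label{odd}
For every odd \(r\geq3\), there is a smooth affine \(\Q\)-scheme on which no algorithm decides whether a vector bundle of rank \(r\) splits. The same holds for splitting over any given real field.
\end{coro}
\begin{proof}
Write \(r=2k+1\). Let \(HP^{2k}=Sp_{4k+2}/(Sp_2\times Sp_{4k})\) be the quaternionic projective space of \cite{PW}, a smooth affine variety with a tautological bundle \(\mathscr{U}\) of rank two. Its real points contain \(\mathbb{CP}^{2k}\), on which \(\mathscr{U}\) is the real bundle underlying the tautological line bundle. On \(Z\times(HP^{2k})^{k-1}\), consider
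\[E_t\oplus\mathscr{U}_1\oplus\cdots\oplus\mathscr{U}_{k-1}.\]
This bundle splits if \(t\in\mathscr{R}\).

Conversely, suppose that it splits over a real field, and hence over \(\R\). The complement restricts to an oriented bundle of rank \(2k\) on \(M\times(\mathbb{CP}^{2k})^{k-1}\). In degrees at most \(4k\), the cohomology of this space is \(H^*(M)[y_1,\ldots,y_{k-1}]\). The Euler class \(e\) of the complement is divisible by \(2\), because \(f^*V_b\) has trivial Stiefel-Whitney classes. Rationally it satisfies
\[e^2=f^*p_1(V_b)\,y_1^2\cdots y_{k-1}^2.\]
Write \(e=e_0+e_2+\cdots\) according to the degree in \(H^*(M)\). Then \(e_0^2=0\), so \(e_0=0\) and \(e_2^2\) equals the right-hand side. Setting all \(y_j=1\) in \(e_2\) gives a class \(2f^*x(n)\) whose square is rationally \(f^*p_1(V_b)\). As before, \(t\in\mathscr{R}\).
\end{proof}
\begin{remark}
The first obstruction to splitting, Morel's Euler class in \(H^3(Z,\mathbf{K}^{MW}_3)=\widetilde{CH}^3(Z)\), vanishes for every \(E_t\). Indeed, on \(X\) it is the Mayer-Vietoris boundary of the classes of the maps \(p\circ\gamma_J^{b_J}\) in \(H^2(W_J,\mathbf{K}_3^{MW})\). By (\ref{clutch}), these come from \(H^2(\A^4\setminus0,\mathbf{K}_3^{MW})=0\).
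\end{remark}

\section{Generators of polynomial ideals}\label{gen}
\begin{theorem}\label{ideals}
Let \(\mathscr{R}\subseteq\Z\) be recursively enumerable. There is a computable sequence \((I_t)_{t\in\Z}\) of prime ideals of height \(10\) in \(\Q[x_1,\ldots,x_{19}]\), defining smooth schemes, such that for every real field \(K\):
\begin{enumerate}
\item if \(t\in\mathscr{R}\), then \(\mu(I_t\otimes K)\leq12\);
\item if \(t\notin\mathscr{R}\), then \(\mu(I_t\otimes K)=13\).
\end{enumerate}
\end{theorem}
\begin{proof}
Take \(Z\) and \(E_t\) from Theorem \ref{main} and put \(Z_t=\mathrm{Spec}\,\mathrm{Sym}(E_t)\). This is a smooth integral affine scheme of dimension \(9\). Its cotangent bundle is stably equivalent to the pull-back of \(E_t\), which we again denote by \(E_t\).

A smooth affine scheme of dimension \(d\) over an infinite field has a closed embedding in \(\A^{2d+1}\) (see \cite{Sw}). An embedding of \(Z_t\) in \(\A^{19}\) can be found by enumerating \(19\)-tuples of functions together with expressions of the given generators of \(O(Z_t)\) in terms of them. Its ideal \(I_t\) is then computed by elimination.

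Let \(C=I_t/I_t^2\). It is projective of rank \(10\), and \(C\oplus E_t\) is stably free by the conormal sequence. Stably free modules of rank greater than \(9\) on \(Z_t\) are free by Bass's cancellation theorem \cite{B}. So \(\mu(C)\leq13\), and Proposition \ref{MK} gives \(\mu(I_t)\leq13\).

If \(t\in\mathscr{R}\), then \(E_t\cong E'\oplus O\). The module \(C\oplus E'\) is stably free of rank \(12\), hence free. The same argument gives \(\mu(I_t)\leq12\).

Conversely, suppose that \(\mu(I_t\otimes K)\leq12\). The kernel of a surjection \(O^{\oplus12}\longrightarrow C_K\) has rank \(2\) and is stably equivalent to \((E_t)_K\). Restricting it to the zero section \(Z_K\), we get condition (4) of Theorem \ref{main}. Hence \(t\in\mathscr{R}\).
\end{proof}
Theorem \ref{intro2} follows by taking \(K=\Q\) and \(\mathscr{R}\) not recursive.

\end{document}
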